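\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{admissible}[theorem]{Admissibility condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\bi}{\mathsf i}
\newcommand{\bk}{\mathsf k}
\newcommand{\dd}{\,\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Generic sound speeds and arbitrary sources]{Determining a generic sound speed and an arbitrary source from a single passive boundary observation}
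\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A wave in $\R^3$ starts from an unknown state in an unknown medium and is recorded once on a surrounding sphere. We prove that for a residual set of smooth sound speeds this record determines both the speed and the initial pressure, for every nonzero pressure compactly supported inside the sphere. Uniqueness holds among all $C^{1,1}$ speeds and all square integrable pressures. This settles the joint recovery problem of thermoacoustic and photoacoustic tomography for generic speeds, with no exceptional sources.

If the speed is known near the sphere and is generic there, no genericity is needed in the interior. One record then determines any bounded measurable speed, any $W^{2,\infty}$ density and any nonzero pair of initial data. The same holds for the heat and Schr\"odinger equations. The proofs use scattering resonances far from the real frequency axis. An arbitrarily weak coating of the medium creates enough of them to probe the interior, and forces every source to excite them.
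\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The passive inverse problem and summary of the results}

Let $\Omega\subset\R^3$ be an open ball centred at the origin, and consider
\begin{equation}\label{eq:wave}
\begin{cases}
c(x)^{-2}\partial_t^2u-\nabla\cdot(\sigma(x)\nabla u)=0,&(x,t)\in\R^3\times\R_+,\\
u|_{t=0}=f,\qquad \partial_tu|_{t=0}=h.
\end{cases}
\end{equation}
The coefficients are positive. Outside $\Omega$ we have $c=\sigma=1$ and $f=h=0$. The passive boundary observation is
\begin{equation}\label{eq:obs}
\cM_{f,h,c,\sigma}=u|_{\partial\Omega\times\R_+}.
\end{equation}
Following Chen, Jiang, Liu, Lo and Tao \cite{CJLLT}, we ask whether \eqref{eq:obs} determines the source $(f,h)$ together with the medium $(c,\sigma)$. The source must of course be nonzero.

The central case is $\sigma\equiv1$, $h\equiv0$, which models thermoacoustic and photoacoustic tomography (TAT/PAT). We then write $\cM_{f,c}$. Knox and Moradifam \cite[Remark~2.5]{KM} conjectured that $\cM_{f,c}$ determines both $f$ and $c$ in general. We prove this for generic speeds.

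\begin{theorem}\label{thm:intro1}
For a residual set of smooth sound speeds $c$, and for every nonzero $f\in L^2$ with compact support in $\Omega$, the observation $\cM_{f,c}$ determines both $f$ and $c$.
\end{theorem}

The residual set does not depend on $f$, and the competing pair need not be generic or close to $(f,c)$. In the second result only a known background is generic, while the unknowns are arbitrary.

\begin{theorem}\label{thm:intro2}
For a residual set of smooth backgrounds $c_0$, the map $(f,h,c,\sigma)\mapsto\cM_{f,h,c,\sigma}$ is injective on the set of all configurations with $c\in L^\infty$, $\sigma\in W^{2,\infty}$ and $0\ne(f,h)\in L^2\times L^2$ that agree with $(0,0,c_0,1)$ near $\partial\Omega$.
\end{theorem}

The precise statements are Theorems~\ref{thm:pat} and~\ref{thm:general}, and Theorem~\ref{thm:other} treats the heat and Schr\"odinger equations. All unknowns depend on three variables, as does the observation. Thus the reduction of the number of variables imposed in \cite{CJLLT} is not needed for these backgrounds.

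Some condition on the background is necessary in Theorem~\ref{thm:intro2}, since its conclusion fails for $c_0\equiv1$ (Proposition~\ref{prop:example}). We do not know whether Theorem~\ref{thm:intro1} has exceptional speeds. In particular, we do not settle the conjecture for a prescribed speed such as $c\equiv1$. For the wave equation we use the whole time axis, and we prove no stability estimate.

\subsection{Historical account}

If one of $f$ and $c$ is known, the recovery of the other is well understood under suitable geometric conditions \cite{SU09,SU13a}. If both are unknown, the linearized problem is unstable in every scale of Sobolev spaces \cite{SU13b}.

Finch and Hickmann \cite{FH} related the joint problem to interior transmission eigenvalues and treated radial speeds. Liu and Uhlmann \cite{LU} introduced low-frequency expansions, which were developed further in \cite{KM}. Kian and Uhlmann \cite{KU} proved uniqueness under a monotonicity condition, and Kian and Liu \cite{KL} proved uniqueness and stability for classes of piecewise constant speeds. The paper \cite{CJLLT} combines low and high frequencies. It covers configurations with separated variables, piecewise constant configurations, and four unknown functions of one variable each; see also \cite{JLNZ}. Other recent results assume a relation between source and speed \cite{Mor1} or an inequality between the differences of the unknowns \cite{MZ}. Each of these results imposes structure on the unknowns, and the general problem is listed as open in \cite{Mor2}.

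In one dimension Feizmohammadi \cite{Fei} obtained global uniqueness by spectral methods. On closed manifolds, Feizmohammadi and Krupchyk \cite{FK} proved generic results for a potential and an initial state, using the eigenfunctions visible in one solution. In $\R^3$ we use resonant states in a similar role. These are not orthogonal, and a source may fail to excite any given one.

\subsection{The method}

The Laplace transform $U(s)$ of the wave continues meromorphically to $\Re s<0$. If two configurations have the same observation, certain pairings of $U(-s)$ with the difference of the media have no poles when $\Re s$ is large. We show that this forces the media to agree, provided that one of them carries a suitable coating. The argument has three parts.

\begin{enumerate}
\item \textbf{Resonances of a weak layer.} A radial layer vanishing to finite order at $\partial\Omega$ has at least $c\ell$ resonances of size comparable to $\ell$ in the $\ell$th angular channel, however weak it is. This is known from the counting of resonances \cite{Zw,St}. For related generic lower bounds see \cite{CH}.

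\item \textbf{Splitting and excitation.} Inside the layer we place a sequence of very thin shells. Each shell splits the multiplicity $2\ell+1$ for a band of channels. It also couples all the resulting states to the value of the wave at one point. We prove that no nonzero source can avoid exciting them.

\item \textbf{Spectral gaps.} Consequently the difference of the two Green functions is exponentially small on infinitely many bands of spherical harmonics. If the media differ in the coating, this contradicts finite propagation speed, in the spirit of Beurling's gap theorem. If they differ only further inside, it contradicts the scattering by the shells.
\end{enumerate}

Coatings can be arbitrarily small in any $C^k$ norm, and Baire's theorem gives the generic statements. To pass from Green functions to coefficients we use the solutions of Sylvester and Uhlmann \cite{SyU} and the boundary control method \cite{Bel,Tat}.

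\subsection{Organization of the paper}

Section~\ref{sec:main} states the results. Section~\ref{sec:setup} reduces the three equations to one stationary problem and collects the complex analysis that we need. Section~\ref{sec:coat} constructs the coating and proves the gap estimate. Section~\ref{sec:unique} proves uniqueness for coated media, and Section~\ref{sec:baire} deduces the main theorems. The appendices contain a lemma on spherical harmonics and the counterexample.

\section{Statement of main results}\label{sec:main}

Let $\mathscr C$ be the set of positive functions in $C^\infty(\R^3)$ that equal $1$ outside $\Omega$. Let $\mathscr V$ be the space of real functions in $C^\infty(\R^3)$ that vanish outside $\Omega$. With the $C^\infty$ topology both are Baire spaces. A subset is \emph{residual} if it contains a countable intersection of dense open sets.

\subsection{Joint recovery in TAT/PAT}

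\begin{theorem}\label{thm:pat}
There is a residual set $\mathscr G\subset\mathscr C$ with the following property. Let $c\in\mathscr G$, and let $f\in L^2(\R^3)$ be nonzero with compact support in $\Omega$. Let $\tilde c\in C^{1,1}(\R^3)$ be positive and let $\tilde f\in L^2(\R^3)$, with $\tilde c=1$ and $\tilde f=0$ outside $\Omega$. If $\cM_{f,c}=\cM_{\tilde f,\tilde c}$, then
\[
c=\tilde c\qquad\text{and}\qquad f=\tilde f.
\]
\end{theorem}

\subsection{Simultaneous recovery for the general hyperbolic system}

\begin{admissible}\label{adm}
Given $c_0\in\mathscr C$, a configuration $(f,h,c,\sigma)$ is admissible if the following hold.
\begin{enumerate}
\item[(i)] $f,h\in L^2(\R^3)$ and $(f,h)\ne(0,0)$.
\item[(ii)] $c\in L^\infty(\R^3)$ and $\sigma\in W^{2,\infty}(\R^3)$ have positive lower bounds.
\item[(iii)] $f$, $h$, $c-c_0$ and $\sigma-1$ have compact support in $\Omega$.
\end{enumerate}
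\end{admissible}

\begin{theorem}\label{thm:general}
The set $\mathscr G$ can be chosen so that the following holds for every $c_0\in\mathscr G$. If two admissible configurations satisfy $\cM_{f,h,c,\sigma}=\cM_{\tilde f,\tilde h,\tilde c,\tilde\sigma}$, then
\[
(f,h,c,\sigma)=(\tilde f,\tilde h,\tilde c,\tilde\sigma)\qquad\text{a.e. in }\R^3.
\]
\end{theorem}

\begin{remark}
The conclusion depends only on the germ of $c_0$ at $\partial\Omega$. There is no non-trapping assumption, and the medium is recovered everywhere, including outside the support of the source. Since $\mathscr G$ is dense, $c_0$ may be arbitrarily close to $1$ in $C^\infty$.
\end{remark}

\begin{proposition}\label{prop:example}
For $c_0\equiv1$ there are two smooth admissible configurations with the same observation, the same source and different media.
\end{proposition}

\subsection{Joint recovery for parabolic and Schr\"odinger equations}

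Consider in $\R^3\times\R_+$ the problems
\begin{alignat}{2}
c^{-2}\partial_tu-\nabla\cdot(\sigma\nabla u)&=0,&\qquad u|_{t=0}&=f,\label{eq:heat}\\
\mathrm i\partial_tu+\Delta u-Vu&=0,&\qquad u|_{t=0}&=f.\label{eq:schr}
\end{alignat}
In both cases the observation is $u|_{\partial\Omega\times\R_+}$.

\begin{theorem}\label{thm:other}
\leavevmode
\begin{enumerate}
\item[(i)] Theorems~\ref{thm:pat} and~\ref{thm:general} hold for \eqref{eq:heat}, with $h$ omitted.
\item[(ii)] For a residual set of $V_0\in\mathscr V$, the observation for \eqref{eq:schr} is injective on the set of all $(f,V)$ such that $0\ne f\in L^2(\R^3)$, $V\in L^\infty(\R^3)$ is real, and $f$ and $V-V_0$ have compact support in $\Omega$.
\end{enumerate}
\end{theorem}

\section{Mathematical setting and forward problems}\label{sec:setup}

We write $B_r=\{|x|<r\}$ and $S=\partial B_1$. All pairings $\langle\cdot,\cdot\rangle$ are bilinear, and $E^t$ is the corresponding transpose of $E$. Let $\mathcal H_\ell\subset L^2(S)$ be the space of spherical harmonics of degree $\ell$, and let $\Pi_\ell$ be the projection onto it. The reproducing kernel of $\mathcal H_\ell$ is $Z^\ell_\omega(\omega')=\frac{2\ell+1}{4\pi}P_\ell(\omega\cdot\omega')$. In estimates, $c$, $C$ and $p$ denote positive constants that may change from line to line.

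\subsection{Laplace transforms}

Solutions are defined by the spectral calculus. As in \cite[Section~3]{CJLLT}, the trace of $u$ is the time derivative of the trace of $\int_0^tu$. The observation therefore determines the traces of the Laplace transforms. All three equations lead to
\begin{equation}\label{eq:stat}
(-\Delta+s^2+Q(s))U(s)=\Psi(s),\qquad Q(s)=Q^0+s^2Q^1,\quad\Psi(s)=\Psi^0+s\Psi^1.
\end{equation}
For \eqref{eq:wave}, take $U=\sqrt\sigma\int_0^\infty e^{-st}u\dd t$. Then
\begin{equation}\label{eq:liouville}
Q^0=\frac{\Delta\sqrt\sigma}{\sqrt\sigma},\qquad Q^1=\frac1{c^2\sigma}-1,\qquad\Psi=\frac{h+sf}{c^2\sqrt\sigma}.
\end{equation}
For \eqref{eq:heat}, replace $e^{-st}$ by $e^{-s^2t}$. This gives the same $Q$, with $\Psi=f/(c^2\sqrt\sigma)$. For \eqref{eq:schr}, take $U=\mathrm i\int_0^\infty e^{-\mathrm is^2t}u\dd t$ with $\Im s^2<0$. This gives $Q=V$ and $\Psi=f$.

By a \emph{pair} $(Q,\Psi)$ we mean real $Q^0,Q^1\in L^\infty$ and $\Psi^0,\Psi^1\in L^2$, all supported in $\overline\Omega$, such that $n=1+Q^1$ has a positive lower bound. The operator $L=n^{-1}(-\Delta+Q^0)$ with domain $H^2(\R^3)$ is self-adjoint and bounded below in $L^2(n\dd x)$. Fix a large $s_*$ and put
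\[
\HH=\{\Re s\ge s_*\}.
\]
A function with values in a Banach space is called \emph{tempered} if it is holomorphic near $\HH$ and polynomially bounded on $\HH$. For $s\in\HH$ the point $-s^2$ has distance at least $1$ from the spectrum of $L$. Hence
\[
\cR(s)=(-\Delta+s^2+Q(s))^{-1}=(L+s^2)^{-1}n^{-1}
\]
is tempered as an operator from $L^2$ to $H^2$, and $U=\cR\Psi$. The kernel $G(x,y;s)$ of $\cR$ is symmetric. Since $H^2(\R^3)$ embeds in the bounded continuous functions, $G(x,\cdot)$ is tempered in $L^2$, uniformly in $x$.

Two pairs are \emph{indistinguishable} if $U(s)=\tilde U(s)$ outside $\Omega$ for all $s\in\HH$. Equal observations give indistinguishable pairs, by uniqueness for the exterior Dirichlet problem and analyticity in $s$.

\subsection{Meromorphic continuation}

Let $G_0(s)$ be the operator with kernel $e^{-s|x-y|}/(4\pi|x-y|)$. By the analytic Fredholm theorem in $L^2(\Omega)$, the formula
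\begin{equation}\label{eq:cont}
U(s)=G_0(s)\bigl(I+Q(s)G_0(s)\bigr)^{-1}\Psi(s)
\end{equation}
continues $U$ meromorphically to $\mathbb C$, with values in $H^2_{\rm loc}$. Equation \eqref{eq:stat} persists, and so does the equality $U=\tilde U$ outside $\Omega$. For $s\in\HH$ we write
\[
U^-(s)=U(-s),\qquad\Psi^-(s)=\Psi(-s).
\]
Since $Q$ is even, $(-\Delta+s^2+Q)U^-=\Psi^-$.

\begin{lemma}\label{lem:source}
If $\cR\Psi$ vanishes outside $\Omega$ for all $s\in\HH$, then $\Psi=0$.
\end{lemma}

\begin{proof}
By continuation $U^-$ is supported in $\overline\Omega$, so it equals $\cR\Psi^-$. Adding and subtracting, we see that $(L+s^2)^{-1}n^{-1}\Psi^i$ is supported in $\overline\Omega$ for $i=0,1$. By analyticity this holds whenever $-s^2$ is in the resolvent set. The cyclic subspace of $n^{-1}\Psi^i$ thus consists of functions supported in $\overline\Omega$. By Rellich's theorem $L$ has compact resolvent on this subspace. If it were nonzero, it would contain a compactly supported eigenfunction, contrary to unique continuation.
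\end{proof}

\subsection{Delays and approximate zeros}

The \emph{delay} of a tempered function $\Phi$ is
\[
\tau(\Phi)=-\limsup_{s\to+\infty}s^{-1}\log\|\Phi(s)\|\in[0,\infty],
\]
where $s$ is real. For the Laplace transform of a signal, it is the first arrival time. If $\|\Phi\|\le C|s|^p$ on $\HH$, the Phragm\'en--Lindel\"of theorem gives
\begin{equation}\label{eq:PL}
\|\Phi(s)\|\le C|s|^pe^{-T(\Re s-s_*)},\qquad s\in\HH,
\end{equation}
for every finite $T\in[0,\tau(\Phi)]$, with the same $C$ and $p$. Hence $\tau(\Phi)<\infty$ unless $\Phi\equiv0$. It also follows that $\tau(\Phi)$ is the infimum of $\tau(\lambda\Phi)$ over any norming family of linear functionals $\lambda$.

\begin{lemma}\label{lem:zeros}
Let $\mathcal U\subset\mathbb C$ be a bounded domain, let $\mathcal K\subset\mathcal U$ be compact, and let $\eta>0$. There is $\eta'>0$ with the following property. Along a sequence $N\to\infty$, let $\Phi_N$ be holomorphic on $N\mathcal U$ with $|\Phi_N|\le e^{o(N)}$. Suppose that $|\Phi_N|\le e^{-\eta N}$ at no fewer than $\eta N$ points $s_k\in N\mathcal K$ satisfying $|s_k-s_{k'}|\ge\eta|k-k'|$. Then $|\Phi_N|\le e^{-\eta'N}$ on $N\mathcal K$ for large $N$.
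\end{lemma}

\begin{proof}
Let $\varrho>0$ be small. Some disc of radius $\varrho N$ centred in $N\mathcal K$ contains $m=\lceil c\varrho^2N\rceil$ of the points. On this disc the Lagrange polynomial of $\Phi_N$ at these points is bounded by
\[
e^{-\eta N}\frac{(4\varrho N/\eta)^{m-1}}{(m-1)!}\le e^{-\eta N}(C/\varrho)^m.
\]
By Hermite's contour formula the remainder is at most $e^{o(N)}(C\varrho)^m$. Here $c$ and $C$ do not depend on $\varrho$. For a small fixed $\varrho$ both terms are exponentially small in $N$. The two-constants theorem carries the estimate from the disc to $N\mathcal K$.
\end{proof}

Fix the interval $\cI=[\frac14,\frac12]$ and put $\HH_N=\{s\in\HH:|s|\le\frac9{10}N\}$. The next lemma turns smallness at scale $N$ into a delay of the limit function.

\begin{lemma}\label{lem:transfer}
There is an absolute constant $c_1>0$ with the following property. Along a sequence $N\to\infty$, let $\Phi_N$ be holomorphic near $\HH_N$ and converge pointwise to a tempered function $\Phi$. Suppose that
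\[
|\Phi_N|\le e^{o(N)}\ \text{ on }\HH_N,\qquad|\Phi_N|\le C|s|^p\ \text{ if }\Re s=s_*,\qquad|\Phi_N|\le e^{-\eta N}\ \text{ on }N\cI.
\]
Then $\tau(\Phi)\ge c_1\eta$.
\end{lemma}

\begin{proof}
Consider the half-disc $\{\Re s>s_*,\ |s-s_*|<\frac45N\}$, slit along $N\cI$. Fix a real $s>s_*$. For large $N$, the harmonic measure of the arc at $s$ is $O((s-s_*)/N)$. By scaling and Hopf's lemma, that of the slit is at least $c_1(s-s_*)/N$. Apply the maximum principle to $\log|\Phi_N/(Cs^p)|$, with $C\ge1$, and let $N\to\infty$. This gives $|\Phi(s)|\le Cs^pe^{-c_1\eta(s-s_*)}$.
\end{proof}

\section{Resonances of coated media}\label{sec:coat}

In this section and the next, $\Omega=B_R$ with $R>1$. We fix $\kappa\in\{0,2\}$. The value $\kappa=2$ corresponds to a perturbation of the speed, and $\kappa=0$ to a perturbation of the potential.

\subsection{Step 1: The radial layer}

Fix an integer $M\ge3$. Let $b_0(r)$ be a real radial function with $|b_0|\le\frac14$ that is smooth for $r<R$ and vanishes near $[0,1]$. Assume that $b_0=\epsilon(R-r)_+^M$ near $[R,\infty)$, for some $\epsilon>0$.

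A function $r^{-1}v(r)Y$ with $Y\in\mathcal H_\ell$ is annihilated by $-\Delta+s^2+s^\kappa b_0$ when
\begin{equation}\label{eq:ode}
v''=\bigl(s^2+s^\kappa b_0+\ell(\ell+1)r^{-2}\bigr)v.
\end{equation}
Put $\nu=\ell+\frac12$, $\bi=\sqrt rI_\nu(sr)$ and $\bk=\sqrt rK_\nu(sr)$, so that $\bk\bi'-\bk'\bi=1$. Let $\phi_\ell$ be the solution of \eqref{eq:ode} that equals $\bi$ for $r\le1$. For $r\ge R$ write $\phi_\ell=\alpha_1\bi+\alpha_2\bk$.

Under $s\mapsto-s$ the function $\bk$ becomes a multiple of $\bk+(-1)^\ell\pi\bi$. Let $g_\ell^+$ and $g_\ell^-$ be the Green functions of \eqref{eq:ode} that are regular at $0$ and are, for large $r$, multiples of $\bk$ and of $\bk+(-1)^\ell\pi\bi$, respectively. The corresponding Wronskians are $\alpha_1$ and $\alpha_1(1-\zeta_\ell)$, where $\zeta_\ell=(-1)^\ell\pi\alpha_2/\alpha_1$. Subtracting the two Green functions gives
\begin{equation}\label{eq:gamma}
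g_\ell^-(r,r')=g_\ell^+(r,r')+\gamma_\ell\frac{\phi_\ell(r)\phi_\ell(r')}{\phi_\ell(1)^2},\qquad
\gamma_\ell=\frac{(-1)^\ell\pi\,\phi_\ell(1)^2}{\alpha_1^2(1-\zeta_\ell)}.
\end{equation}
The resonances of the layer correspond to the solutions of $\zeta_\ell=1$. Let $z_0=0.6627\ldots$ be the positive zero of
\[
\xi(z)=\sqrt{1+z^2}+\log\frac z{1+\sqrt{1+z^2}},
\]
and put $z_*=z_0/R$.

\begin{proposition}\label{prop:res}
There are $\eta_0,\rho>0$ with the following property. For each large $\ell$ there are points $s_k$, $|k|\le\eta_0\ell$, with
\[
|s_k-\ell z_*|\le\ell z_*/10,\qquad|s_k-s_{k'}|\ge\eta_0|k-k'|,
\]
such that the following hold on each disc $\Delta_k=\{|s-s_k|\le\rho\}$, for $1\le r\le R$.
\begin{enumerate}
\item[(a)] For every $\ell'\ne\ell$ we have $\zeta_{\ell'}\ne1$ and $|\gamma_{\ell'}\phi_{\ell'}(r)/\phi_{\ell'}(1)|\le e^{-\eta_0\ell}$. Also $|\phi_\ell(r)|\ge|\phi_\ell(1)|>0$.
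\item[(b)] The function $1/\gamma_\ell$ is holomorphic and vanishes only at $s_k$. It has a holomorphic inverse $z\mapsto s(z)$ on $|z|\le1$, with $|s(z)-s_k|\le e^{-\eta_0\ell}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $|s|\to\infty$ with $|\arg s|\le\pi/8$, and put $\mu(r)=\sqrt{s^2+\nu^2/r^2}$. The modulus $|\mu|\ge|s|$ increases with $\nu$ and decreases with $r$. Uniformly in $\ell\ge0$ and $1\le r\le R$,
\begin{equation}\label{eq:debye}
\bi^2\sim\frac{e^{2\nu\xi(sr/\nu)}}{2\pi\mu},\qquad\bi\bk\sim\frac1{2\mu},\qquad\frac{\bi'}{\bi}\sim\mu.
\end{equation}
For large $\nu$ these are the Debye expansions \cite[Chapter~10]{Olv}. For bounded $\nu$ they are the expansions for large argument.

The function $w=\phi_\ell'/\phi_\ell-\bi'/\bi$ satisfies $w'+(2\bi'/\bi+w)w=s^\kappa b_0$ and $w(1)=0$. Hence
\[
w(r)=s^\kappa\int_1^rb_0(t)\exp\Bigl(-\int_t^r(2\bi'/\bi+w)\Bigr)\dd t.
\]
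As long as $|w|\le|s|/2$, we have $\Re(2\bi'/\bi+w)\ge|\mu|$, and the formula gives $|w|\le|s|/4$. The latter bound therefore holds on all of $[1,R]$, and
\begin{equation}\label{eq:growth}
c(|s|+\ell)\le\Re(\phi_\ell'/\phi_\ell)\le C(|s|+\ell).
\end{equation}
From now on write $\mu=\mu(R)$. Since $|b_0|\le C(R-r)^M$, the formula also gives $|w(r)|\le C|\mu|(R-r+|\mu|^{-1})^M$. Substituting $t=R-t'/|\mu|$ and using dominated convergence, we obtain
\[
w(R)\sim\epsilon M!\,s^\kappa(2\mu)^{-M-1}.
\]
At $r=R$ we have $\alpha_1=(1+\bi\bk w)\phi_\ell/\bi$ and $\alpha_2=-\bi\phi_\ell w$, and $\bi\bk w\to0$. Therefore
\begin{gather}
\zeta_\ell\sim(-1)^{\ell+1}\epsilon M!\,s^\kappa(2\mu)^{-M-2}e^{2\nu\xi(sR/\nu)},\label{eq:zeta}\\
\frac1{\gamma_\ell}=\Lambda_\ell\Bigl(1-\frac1{\zeta_\ell}\Bigr),\qquad
\Lambda_\ell=\bigl[w(1+\bi\bk w)\bigr](R)\,\frac{\phi_\ell(R)^2}{\phi_\ell(1)^2}.\label{eq:Lambda}
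\end{gather}

By \eqref{eq:zeta}, a branch of $\ell^{-1}\log\bigl((-1)^{\ell+1}\zeta_\ell(\ell z)\bigr)$ converges uniformly to $2\xi(Rz)$ near $z_*$. The limit has a simple zero at $z_*$. These functions are thus uniformly bi-Lipschitz on a small disc about $z_*$, and their images contain a fixed disc about $0$. Solving $\zeta_\ell=1$ gives points $s_k$ with the stated number and spacing, and with $c\le|\zeta_\ell'(s_k)|\le C$. For small $\rho$ we have $\frac12\le|\zeta_\ell|\le2$ on $\Delta_k$, and $\zeta_\ell=1$ only at the centre.

The modulus of the right-hand side of \eqref{eq:zeta} decreases in $\nu$. Indeed, $|\mu|$ increases, and
\[
\partial_\nu\Re\bigl(\nu\xi(sR/\nu)\bigr)=\log\frac{|sR|}{|\nu+\sqrt{\nu^2+s^2R^2}|}<0.
\]
At $sR/\nu=z_0$ this derivative equals $-\sqrt{1+z_0^2}<-1$. Shrinking the disc about $z_*$ if necessary, we conclude that on $\Delta_k$
\[
|\zeta_{\ell'}|\ge2\quad(\ell'<\ell),\qquad|\zeta_{\ell'}|\le\tfrac12\quad(\ell'>\ell).
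\]
Together with \eqref{eq:growth} and \eqref{eq:Lambda}, this proves (a).

On a disc of radius $c\ell$ about $s_k$, the harmonic function $\log|\Lambda_\ell|$ lies between $c\ell$ and $C\ell$. It therefore varies by $O(1)$ on $\Delta_k$. Now (b) follows from \eqref{eq:Lambda} and Rouch\'e's theorem.
\end{proof}

\subsection{Step 2: The shells}

The following lemma is proved in Appendix~\ref{app:split}. Here and below, the exponents are not optimized.

\begin{lemma}\label{lem:split}
For every large $N$ and every $\omega\in S$ there is a real spherical polynomial $\beta_{N,\omega}$ of degree at most $3N$ with the following properties.
\begin{enumerate}
\item[(a)] $|\beta_{N,\omega}|\le2$, and $\Pi_k\beta_{N,\omega}=0$ for $2<k\le\frac85N$.
\item[(b)] For $N\le\ell\le\frac{11}{10}N$, the eigenvalues of $\Pi_\ell\beta_{N,\omega}\Pi_\ell$ on $\mathcal H_\ell$ are simple and at least $N^{-25}$ apart. Every real unit eigenfunction $v^0$ satisfies $|v^0(\omega)|\ge N^{-10}$.
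\end{enumerate}
\end{lemma}

Fix a countable dense set $\mathcal D\subset S$. Choose a sequence $(\omega_j,\omega_j')$ in which every pair of points of $\mathcal D$ occurs infinitely often. Take a large integer $N_1$, and put $N_{j+1}=N_j^{1000}$ and $h_j=N_j^{-200}$. Fix a real $\chi\in C_c^\infty(1,2)$ with integral $1$. With $N=N_j$, define
\begin{align*}
\beta_j&=\beta_{N,\omega_j}+\sum_{k\le2N}\bigl(N^{-50}Z^k_{\omega_j}+N^{-70}Z^k_{\omega_j'}\bigr),\\
b_j(x)&=e^{-\sqrt N}\chi\Bigl(\frac{1-|x|}{h_j}\Bigr)\beta_j\Bigl(\frac x{|x|}\Bigr),\qquad\varepsilon_j=e^{-\sqrt N}h_j.
\end{align*}
The series $\sum_{j\ge1}b_j$ converges in $C^\infty(\R^3)$, and its sum tends to $0$ in $C^\infty$ as $N_1\to\infty$. We call $b_*=\sum_{j\ge0}b_j$ a \emph{coating}. It belongs to $C^{M-1}(\R^3)$, and its norm in this space can be made arbitrarily small.

\begin{definition}
A pair $(Q,\Psi)$ is \emph{coated} if $\Psi\ne0$ and the coefficients of $Q-s^\kappa b_*$ and of $\Psi$ have compact support in $B_1$.
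\end{definition}

Fix a coated pair and put $q=Q-s^\kappa b_0$, which is supported in $\overline{B_1}$. For $1\le r\le R$, let $E_r:L^2(S)\to L^2(B_r)$ send $Y$ to the solution of $(-\Delta+s^2+s^\kappa b_0)v=0$ in $B_r$ with $v(r\,\cdot)=Y$. Writing $E_r$ in terms of the harmonic extension and the Dirichlet resolvent shows that it is tempered. For a tempered $\psi$ with values in $L^2(B_r)$, define
\[
[\psi]_r=E_r^t(\psi-q\cR\psi)\in L^2(S).
\]
Since $(-\Delta+s^2+s^\kappa b_0)\cR\psi=\psi-q\cR\psi$, separation of variables gives
\begin{equation}\label{eq:trace}
\Pi_\ell(\cR\psi)(r\,\cdot)=r^{-2}g_\ell^+(r,r)\,\Pi_\ell[\psi]_r.
\end{equation}
For large real $s$ the comparison principle gives $c_\ell/s\le g_\ell^+(r,r)\le1$. By the remark after \eqref{eq:PL}, we obtain for $r=1$
\begin{equation}\label{eq:delays}
\tau([\psi]_1)=\tau\bigl((\cR\psi)|_S\bigr)=\inf_{\omega\in\mathcal D}\tau\bigl((\cR\psi)(\omega)\bigr).
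\end{equation}
The same holds with any other dense set in place of $\mathcal D$. Finally, define the tempered operator $K$ on $L^2(S)$ by
\[
K=E_1^t(q-q\cR q)E_1.
\]
On the band $N_j\le\ell\le\frac{11}{10}N_j$, only the $j$th shell matters.

\begin{lemma}\label{lem:born}
Let $N=N_j$ be large, let $N\le\ell\le\frac{11}{10}N$, and let $s\in\HH_N$. Then
\begin{equation}\label{eq:bornK}
\Pi_\ell K\Pi_\ell=\varepsilon_js^\kappa\bigl(\Pi_\ell\beta_{N,\omega_j}\Pi_\ell+O(N^{-48})\bigr).
\end{equation}
Suppose that $\psi$ is tempered and supported in a fixed compact subset of $B_1$, and put $V=\cR\psi$. Then, with $p$ independent of $j$ and $\ell$,
\begin{equation}\label{eq:bornF}
\Pi_\ell[\psi]_1=-\varepsilon_js^\kappa\bigl(N^{-50}V(\omega_j)Z^\ell_{\omega_j}+N^{-70}V(\omega_j')Z^\ell_{\omega_j'}+O(N^{-90}|s|^p)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $Y\in\mathcal H_\ell$ we have $E_1Y=e(r)Y$, where
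\[
e(1)=1,\qquad\frac{e'}e=\frac\ell r+s\frac{I_{\nu+1}(sr)}{I_\nu(sr)}.
\]
The recurrence $I_\nu/I_{\nu+1}=2(\nu+1)/z+I_{\nu+2}/I_{\nu+1}$ and downward induction on the order give $|I_{\nu+1}(z)/I_\nu(z)|\le1$ for $|z|\le\nu+1$. Hence
\[
|e(r)|\le e^{-(1-r)N/10},\qquad e=1+O(Nh_j)\ \text{ on }\operatorname{supp}b_j.
\]
The region $r\le1-h_{j-1}$ thus contributes $O(N^pe^{-N^{4/5}/10})$ to every integral against $E_1Y$ below. The shells $b_i$ with $i>j$ contribute still less. Both amounts are smaller than $\varepsilon_j$ times any power of $N^{-1}$. The same is true of the term $q\cR q$ in $K$, which contributes $O(N^pe^{-2\sqrt N})$. The remaining part of $\Pi_\ell K\Pi_\ell$ is $\varepsilon_js^\kappa(\Pi_\ell\beta_j\Pi_\ell+O(Nh_j))$. Since $\beta_j=\beta_{N,\omega_j}+O(N^{-48})$ uniformly, \eqref{eq:bornK} follows.

Near $S$ the function $V$ solves a homogeneous equation with smooth coefficients. Each of its $C^k$ norms near $S$ is therefore polynomially bounded in $s$. As above,
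\[
\langle[\psi]_1,Y\rangle=-\varepsilon_js^\kappa\Bigl(\int_S\beta_jVY+O(Nh_j|s|^p)\Bigr).
\]
Replace $V|_S$ by its projection onto degrees less than $N/2$. The uniform error is $O(N^{-100}|s|^p)$. The product of this projection with $Y$ contains only degrees strictly between $N/2$ and $\frac85N$. It is thus orthogonal to $\beta_{N,\omega_j}$, and it is reproduced by $\sum_{k\le2N}Z^k$. This gives \eqref{eq:bornF}.
\end{proof}

\subsection{Step 3: The continued field}

Put $F=[\Psi^-]_1$. If $F$ vanished identically, then $\cR\Psi^-$ would vanish on $S$ by \eqref{eq:trace}, and hence outside $B_1$. Lemma~\ref{lem:source} excludes this, so $\tau(F)<\infty$. Define
\[
\Gamma=\sum_\ell\gamma_\ell\Pi_\ell,\qquad D=\sum_\ell d_\ell\Pi_\ell,\qquad d_\ell=\frac{\phi_\ell(r)}{r\phi_\ell(1)}.
\]

\begin{lemma}\label{lem:rep}
Let $s\in\Delta_k\setminus\{s_k\}$, and suppose that $s$ is not a pole of $U^-$. Then $\mathbf b=E_1^t(\Psi^--qU^-)$ satisfies $\mathbf b=F-K\Gamma\mathbf b$. For $1\le r\le R$ and $\psi\in L^2(B_r)$,
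\begin{equation}\label{eq:rep}
\langle\psi,U^-\rangle=\langle\psi,\cR\Psi^-\rangle+\langle[\psi]_r,D\Gamma\mathbf b\rangle.
\end{equation}
\end{lemma}

\begin{proof}
We have $(-\Delta+s^2+s^\kappa b_0)U^-=\Psi^--qU^-$. By \eqref{eq:cont}, the $\ell$th component of $|x|U^-$ is a multiple of $\bk+(-1)^\ell\pi\bi$ outside $\Omega$. It is therefore obtained from the right-hand side by means of $g_\ell^-$. By \eqref{eq:gamma}, $U^-$ is the sum of a function in $H^2(\R^3)$ and a solution $z$ of $(-\Delta+s^2+s^\kappa b_0)z=0$ in $\R^3$ with $z|_S=\Gamma\mathbf b$. Hence
\[
U^-=z+\cR(\Psi^--qz),\qquad z=E_1\Gamma\mathbf b\ \text{ in }B_1,\qquad z=E_rD\Gamma\mathbf b\ \text{ in }B_r.
\]
Both claims follow by substitution and the symmetry of $\cR$.
\end{proof}

\subsection{Step 4: Spectral gaps}

The next proposition is the main step of the proof.

\begin{proposition}\label{prop:gap}
For each coated pair there are $\eta>0$ and $\omega\in\mathcal D$ with the following property. Let $1\le r\le R$, and let $\psi$ be tempered with values in $L^2(B_r)$. Suppose that $\langle\psi,U^-\rangle$ has no poles in $\HH$. Let $T\in[0,\tau([\psi]_r)]$ be finite. Then for all large $j$ with $\omega_j=\omega$, and with $N=N_j$,
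\begin{equation}\label{eq:gap}
\bigl\|e^{Ts}\,\Pi_\ell[\psi]_r\bigr\|\le e^{-\eta N},\qquad s\in N\cI,\quad N\le\ell\le\tfrac{11}{10}N.
\end{equation}
\end{proposition}

\begin{proof}
The functions $a=e^{Ts}[\psi]_r$ and $\hat F=e^{\tau(F)s}F$ are tempered by \eqref{eq:PL}. Fix $\ell$ in the band, and let $v^0$ be a real unit eigenfunction of $\Pi_\ell\beta_{N,\omega_j}\Pi_\ell$. Let $\mathcal C$ be the circle of radius $\frac12N^{-25}$ about its eigenvalue.

By \eqref{eq:bornK}, for $s\in\HH_N$ the resolvent of $(\varepsilon_js^\kappa)^{-1}\Pi_\ell K\Pi_\ell$ is $O(N^{25})$ on $\mathcal C$. Its Riesz projection $P(s)$ for $\mathcal C$ is holomorphic, symmetric and of rank one. Put $v=Pv^0$. Then
\begin{equation}\label{eq:v}
v=v^0+O(N^{-23}),\qquad P=\frac{\langle v,\cdot\,\rangle\,v}{\langle v,v\rangle}.
\end{equation}

\emph{The residues.} We claim that at every point $s_k$ of Proposition~\ref{prop:res},
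\begin{equation}\label{eq:product}
|\langle a,v\rangle\,\langle v,\hat F\rangle|\le e^{-\eta_0N/2}.
\end{equation}
On $\Delta_k$ write $\Gamma=\Gamma'+\gamma_\ell\Pi_\ell$. By Proposition~\ref{prop:res}(a), the operators $\Gamma'$ and $D\Gamma'$ are holomorphic with norm at most $e^{-\eta_0N}$, and $|d_\ell|\ge1/R$. Put $W=(I+K\Gamma')^{-1}$ and $\mathbf c=\gamma_\ell\Pi_\ell\mathbf b$. Lemma~\ref{lem:rep} gives $\mathbf b=W(F-K\mathbf c)$, and hence
\[
(\gamma_\ell^{-1}+\Pi_\ell WK\Pi_\ell)\mathbf c=\Pi_\ell WF,\qquad
D\Gamma\mathbf b=D\Gamma'WF+(d_\ell-D\Gamma'WK)\mathbf c.
\]
By \eqref{eq:rep} and the hypothesis on $\psi$, the function
\[
\Theta(s)=\bigl\langle a,\,(I-d_\ell^{-1}D\Gamma'WK)(\gamma_\ell^{-1}+\Pi_\ell WK\Pi_\ell)^{-1}\Pi_\ell W\hat F\bigr\rangle
\]
extends holomorphically to $\Delta_k$. The inverse is taken on $\mathcal H_\ell$.

Substitute $s=s(z)$ from Proposition~\ref{prop:res}(b), and let $z$ run over the circle $-\varepsilon_js_k^\kappa\,\mathcal C$, which lies in the unit disc. By Cauchy's estimates, replacing $s(z)$ by $s_k$ changes $a$, $\hat F$ and $K$ by $O(N^pe^{-\eta_0N})$. The resolvent on the circle is $O(N^{25}/\varepsilon_j)=e^{o(N)}$. Thus
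\[
\Theta(s(z))=\bigl\langle a(s_k),(z+\Pi_\ell K(s_k)\Pi_\ell)^{-1}\Pi_\ell\hat F(s_k)\bigr\rangle+O(e^{-\eta_0N+o(N)}).
\]
The integral of the left-hand side over the circle is zero. That of the first term on the right is $2\pi\mathrm i\langle a,P\hat F\rangle(s_k)$. With \eqref{eq:v}, this proves \eqref{eq:product}.

One of the two factors in \eqref{eq:product} is at most $e^{-\eta_0N/4}$ at half or more of the points $s_k$. The points $s_k/N$ lie in a fixed compact subset of $\{\Re z>0,\ |z|<\frac9{10}\}$. Lemma~\ref{lem:zeros} gives $\eta_1>0$, depending only on the layer, such that for large $j$ one of the following holds:
\begin{equation}\label{eq:alt}
\sup_{N\cI}|\langle a,v\rangle|\le e^{-\eta_1N}\qquad\text{or}\qquad\sup_{N\cI}|\langle v,\hat F\rangle|\le e^{-\eta_1N}.
\end{equation}

\emph{Every state is excited.} Put $V=\cR\Psi^-$. By \eqref{eq:delays} we can choose $\omega\in\mathcal D$ with
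\begin{equation}\label{eq:omega}
\tau(V(\omega))<\tau(F)+c_1\eta_1/2.
\end{equation}
This choice does not depend on $\psi$. Suppose that the second alternative in \eqref{eq:alt} occurs, for some $\ell$ and $v^0$, for infinitely many $j$ with $\omega_j=\omega$. For these $j$ put
\[
\Phi_N=-\frac{\langle v,\hat F\rangle}{\varepsilon_js^\kappa N^{-50}v^0(\omega)}.
\]
Recall that $|v^0(\omega)|\ge N^{-10}$. Thus $|\Phi_N|\le e^{o(N)}$ on $\HH_N$, and $|\Phi_N|\le e^{-\eta_1N/2}$ on $N\cI$. Since $\|Z^\ell_\omega\|=O(N^{1/2})$, formulas \eqref{eq:bornF} and \eqref{eq:v} give
\[
\Phi_N=e^{\tau(F)s}\bigl(V(\omega)+O(N^{-9}|s|^p)\bigr).
\]
Lemma~\ref{lem:transfer} now contradicts \eqref{eq:omega}.

For all large $j$ with $\omega_j=\omega$, the first alternative therefore holds for every $\ell$ in the band and every $v^0$. By \eqref{eq:v}, the $2\ell+1$ vectors $v$ differ from an orthonormal basis of $\mathcal H_\ell$ by $O(N^{-23})$ each. This gives \eqref{eq:gap} with $\eta=\eta_1/2$.
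\end{proof}

\section{Joint recovery for coated media}\label{sec:unique}

\begin{theorem}\label{thm:coated}
Let $(Q,\Psi)$ be coated, and let $(\tilde Q,\tilde\Psi)$ be indistinguishable from it. Assume one of the following.
\begin{enumerate}
\item[(i)] The coefficients of $\tilde Q-Q$ and of $\tilde\Psi$ have compact support in $B_1$.
\item[(ii)] We have $\kappa=2$, $Q^0=\tilde Q^0=0$ and $n,\tilde n\in C^{1,1}(\R^3)$. Moreover, $\Psi$ and $\tilde\Psi$ are both even or both odd in $s$.
\end{enumerate}
Then $Q=\tilde Q$ and $\Psi=\tilde\Psi$.
\end{theorem}

By Lemma~\ref{lem:source} it suffices to prove $Q=\tilde Q$.

\subsection{Step 1: A pairing without poles}

Let $r\in[1,R]$ be the smallest number such that $Q=\tilde Q$ in $\{|x|>r\}$. Put
\[
A(x,y)=\tilde G(x,y)-G(x,y),\qquad\psi_x=(Q-\tilde Q)\tilde G(x,\cdot).
\]
Then $\psi_x$ is tempered in $L^2(B_r)$, uniformly in $x$. The resolvent identity gives $\cR\psi_x=A(x,\cdot)$. In particular, $|A(x,y)|\le C|s|^p$ for all $x$ and $y$.

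\begin{lemma}\label{lem:nopoles}
For $|x|\ge r$, the function $\langle\psi_x,U^-\rangle$ has no poles in $\HH$.
\end{lemma}

\begin{proof}
In case (i), the difference $U^--\tilde U^-$ vanishes outside $\Omega$. By unique continuation it vanishes for $|x|\ge r$. It therefore equals $\tilde\cR[(\tilde Q-Q)U^-+\Psi^--\tilde\Psi^-]$. Evaluating at $x$ gives
\[
\langle\psi_x,U^-\rangle=\tilde\cR(\Psi^--\tilde\Psi^-)(x).
\]

In case (ii), put $z=U^--\cR\Psi^-$ and define $\tilde z$ likewise. These functions solve the respective homogeneous equations in $\R^3$. They agree outside $\Omega$, because $\cR\Psi^-=\pm U$ and $\tilde\cR\tilde\Psi^-=\pm\tilde U$ with the same sign. The preceding argument gives $\langle\psi_x,z\rangle=0$. Thus $\langle\psi_x,U^-\rangle=\langle\psi_x,\cR\Psi^-\rangle$.
\end{proof}

\subsection{Step 2: Recovery of the coating}

This step concerns case (ii) only. We show that $n=\tilde n$ near $\partial B_r$. By the minimality of $r$, it then follows that $r=1$ and that $Q-\tilde Q$ has compact support in $B_1$.

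\begin{lemma}\label{lem:short}
There is $T>0$ such that $|A(x,y)|\le Cs^pe^{-2Ts}$ for all $|x|,|y|\ge r$ and all real $s\ge s_*$.
\end{lemma}

\begin{proof}
For real $s$, the maximum principle places both Green functions between $0$ and $e^{-cs|x-y|}/(4\pi|x-y|)$. Combining this with the uniform bound on $A$, we get
\begin{equation}\label{eq:local}
|A(x,y)|\le Cs^pe^{-cs|x-y|}.
\end{equation}
Fix $x\in\partial B_r$. Let $N=N_j$ with $\omega_j=\omega$, where $\omega$ comes from Proposition~\ref{prop:gap}, and let $s\in N\cI$. Let $A_x$ be the function $A(x,r\,\cdot)$ on $S$, set to zero outside the cap of radius $\pi/4$ about $x/r$. By \eqref{eq:local}, the truncation changes it by $O(e^{-cN})$. Define
\[
J(\lambda)=\int_S\int_SA_x(y)A_x(y')P_\lambda(y\cdot y')\dd y\dd y'.
\]
For integers $\ell\ge0$ we have $J(\ell)=\frac{4\pi}{2\ell+1}\|\Pi_\ell A_x\|^2$. The Mehler--Dirichlet formula
\[
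P_\lambda(\cos\theta)=\frac{\sqrt2}\pi\int_0^\theta\frac{\cos((\lambda+\frac12)t)}{\sqrt{\cos t-\cos\theta}}\dd t
\]
shows that $J$ is entire and that $|P_\lambda(\cos\theta)|\le Ce^{\theta|\Im\lambda|}$ for $\theta\le\pi/2$. By \eqref{eq:local}, it follows that $|J|\le CN^p$ on a strip $|\Im\lambda|\le cN$.

Apply Proposition~\ref{prop:gap} to $\psi_x$ with zero delay, and use \eqref{eq:trace}. This gives $|J(\ell)|\le e^{-cN}$ for the integers $\ell$ in $[N,\frac{11}{10}N]$. By Lemma~\ref{lem:zeros}, $|J|\le e^{-cN}$ on $[0,N]$, uniformly for $s\in N\cI$.

For each fixed spherical harmonic $Y$ and all large such $N$, we thus have $|\langle A(x,r\,\cdot),Y\rangle|\le e^{-cN}$ on $N\cI$. The exponent $c$ is independent of $Y$ and $x$. By Lemma~\ref{lem:transfer}, all these functions have delay at least some fixed $2T>0$. Now \eqref{eq:PL} gives the estimate on $\partial B_r\times\partial B_r$. The maximum principle in each variable extends it to the exterior.
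\end{proof}

We finish this step with a standard boundary control argument \cite{Bel}, using products of harmonic functions as in \cite{PBK}. Put $\mathcal O=\{|x|>r\}$. For real $g\in C_c^\infty(\mathcal O\times(0,\infty))$, let $u^g$ solve $n\partial_t^2u-\Delta u=g$ with zero initial data, and define $\tilde u^g$ likewise. By Lemma~\ref{lem:short} and the Paley--Wiener theorem, $u^g=\tilde u^g$ in $\mathcal O\times(0,2T)$. For every harmonic function $H$ on $\R^3$,
\begin{align*}
(\partial_t^2-\partial_{t'}^2)\int nu^g(t)u^{g'}(t')&=\int g(t)u^{g'}(t')-\int u^g(t)g'(t'),\\
\partial_t^2\int nu^g(t)H&=\int g(t)H.
\end{align*}
For $t,t'<2T$ the right-hand sides are the same for both media. Solving these equations and subtracting the integrals over $\mathcal O$, we find
\begin{equation}\label{eq:blago}
\int_{B_r}nu^g(T)u^{g'}(T)=\int_{B_r}\tilde n\tilde u^g(T)\tilde u^{g'}(T),\qquad
\int_{B_r}nu^g(T)H=\int_{B_r}\tilde n\tilde u^g(T)H.
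\end{equation}

Let $\Omega_T$ and $\tilde\Omega_T$ be the sets of points of $B_r$ at travel time less than $T$ from $\partial B_r$ in the two media. The restrictions of the states $u^g(T)$ to $B_r$ form a dense subspace of $L^2(\Omega_T)$, and likewise for the second medium. This is approximate controllability. It follows by duality from Tataru's unique continuation theorem, which holds for time-independent $C^1$ coefficients; see \cite{Tat,KKL}.

By the first identity in \eqref{eq:blago}, the map $u^g(T)\mapsto\tilde u^g(T)$ extends to a unitary map from $L^2(\Omega_T,n\dd x)$ onto $L^2(\tilde\Omega_T,\tilde n\dd x)$. By the second, it sends $H|_{\Omega_T}$ to $H|_{\tilde\Omega_T}$. Hence $n1_{\Omega_T}-\tilde n1_{\tilde\Omega_T}$ is orthogonal to all products of two harmonic functions. As Calder\'on observed, every exponential $e^{\mathrm ix\cdot k}$ is such a product. So $n1_{\Omega_T}=\tilde n1_{\tilde\Omega_T}$, and $n=\tilde n$ near $\partial B_r$.

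\subsection{Step 3: Recovery of the interior}

In both cases, $Q-\tilde Q$ now has compact support in $B_1$. Fix $x$ with $|x|\ge1$. We claim that $A(x,\cdot)$ vanishes identically on $S$.

Suppose not. Then $T=\tau([\psi_x]_1)$ is finite by \eqref{eq:delays}. Let $\omega$ be given by Proposition~\ref{prop:gap}, and take $\omega'\in\mathcal D\setminus\{\pm\omega\}$. Let $N=N_j$ run over the indices with $(\omega_j,\omega_j')=(\omega,\omega')$. The harmonic
\[
Y=Z^N_{\omega'}-P_N(\omega\cdot\omega')Z^N_\omega
\]
satisfies $Y(\omega)=0$ and $\|Y\|=O(N^{1/2})$. For large $N$ we have $Y(\omega')\ge1$, since $P_N(\omega\cdot\omega')\to0$. Put
\[
\Phi_N=-\frac{e^{Ts}\langle[\psi_x]_1,Y\rangle}{\varepsilon_js^\kappa N^{-70}Y(\omega')}.
\]
Then $|\Phi_N|\le e^{o(N)}$ on $\HH_N$. By Proposition~\ref{prop:gap} and Lemma~\ref{lem:nopoles}, $|\Phi_N|\le e^{-\eta N/2}$ on $N\cI$. By \eqref{eq:bornF},
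\[
\Phi_N=e^{Ts}\bigl(A(x,\omega')+O(N^{-19}|s|^p)\bigr).
\]
Lemma~\ref{lem:transfer} gives $\tau(A(x,\omega'))\ge T+c_1\eta/2$. This holds for a dense set of $\omega'$, which contradicts \eqref{eq:delays}. The claim follows.

By uniqueness for the exterior Dirichlet problem, $A(x,y)=0$ whenever $|x|,|y|\ge1$. Fix a real $s\ge s_*$. Let $v$ and $\tilde v$ solve the two homogeneous equations in $B_2$. Multiplying by a cutoff, we can write $v=\cR g$ and $\tilde v=\tilde\cR\tilde g$ in $B_1$, with $g,\tilde g\in L^2$ supported in $\{1<|x|<2\}$. Then
\[
\int_{B_1}(Q-\tilde Q)v\tilde v=\langle g,(\tilde\cR-\cR)\tilde g\rangle=0.
\]
For bounded potentials in three dimensions, the construction of \cite{SyU} provides products $v\tilde v$ converging in $L^1(B_1)$ to any given $e^{\mathrm ix\cdot k}$. Hence $Q(s)=\tilde Q(s)$ for every real $s\ge s_*$. This proves Theorem~\ref{thm:coated}.\qed

\section{Proofs of the main theorems}\label{sec:baire}

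\subsection{Step 1: The exceptional backgrounds}

Let $\Omega$ again be any ball centred at the origin, and fix $\kappa$. For $Q$ or $\Psi$, let $|\cdot|_*$ be the sum of the $H^{-1}(\R^3)$ norms of its two coefficients. For $m\in\mathbb N$, let $\mathcal Z_m$ be the set of real continuous functions $b$, supported in $\overline\Omega$, for which there are indistinguishable pairs with the following properties.
\begin{enumerate}
\item The $L^\infty$ norms of $Q^i,\tilde Q^i$ and the $L^2$ norms of $\Psi^i,\tilde\Psi^i$ are at most $m$, and $n,\tilde n\ge1/m$.
\item $|\Psi|_*\ge1/m$ and $|Q-\tilde Q|_*\ge1/m$.
\item $Q-s^\kappa b$ and $\Psi$ vanish within distance $1/m$ of $\partial\Omega$.
\item Either $\tilde Q-Q$ and $\tilde\Psi$ also vanish there, or condition (ii) of Theorem~\ref{thm:coated} holds with $C^{1,1}$ norms at most $m$.
\end{enumerate}

\begin{lemma}\label{lem:baire}
The set $\mathcal Z_m\cap\mathscr V$ is closed and nowhere dense in $\mathscr V$.
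\end{lemma}

\begin{proof}
We first show that $\mathcal Z_m$ is closed under uniform convergence. Take a convergent sequence in $\mathcal Z_m$ and corresponding pairs. Along a subsequence, the potentials converge weakly-$*$ in $L^\infty$ and the sources converge weakly in $L^2$. Both then converge in $H^{-1}$. After passing to a further subsequence, properties (1)--(4) pass to the limit. The number $s_*$ can be chosen to depend only on $m$. For each $s\in\HH$ the solutions are bounded in $H^2$, so a subsequence converges weakly in $H^2$ and strongly in $L^2(\Omega)$. The limits solve the limiting equations. Hence the limiting pairs are indistinguishable.

Now take a nonempty open subset of $\mathscr V$. Since $C_c^\infty(\Omega)$ is dense in $\mathscr V$, it contains all elements of $\mathscr V$ that are sufficiently $C^k$-close to some $b\in C_c^\infty(\Omega)$, for some $k\ge2$. Choose a smaller concentric open ball containing $\operatorname{supp}b$ and all points of $\Omega$ at distance at least $1/m$ from $\partial\Omega$. A dilation of $x$, with the reciprocal dilation of $s$, preserves the form of \eqref{eq:stat}. We use it to turn the smaller ball into $B_1$.

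Take a coating $b_*$ with $M>k$ and small $C^k$ norm. By Theorem~\ref{thm:coated}, $b+b_*\notin\mathcal Z_m$. The function $b+b_*$ is a limit in $C^k$ of elements of $\mathscr V$, obtained by a small dilation and mollification. By the first part of the proof, these eventually lie outside $\mathcal Z_m$.
\end{proof}

\subsection{Step 2: The hyperbolic, parabolic and Schr\"odinger models}

\begin{proof}[Proof of Theorems~\ref{thm:pat}, \ref{thm:general} and~\ref{thm:other}]
Take $\kappa=2$ and put
\[
\mathscr G=\Bigl\{c\in\mathscr C:\ c^{-2}-1\notin\bigcup_m\mathcal Z_m\Bigr\}.
\]
The map $c\mapsto c^{-2}-1$ is a homeomorphism of $\mathscr C$ onto an open subset of $\mathscr V$. By Lemma~\ref{lem:baire}, $\mathscr G$ is residual.

In the setting of Theorem~\ref{thm:pat}, both sources in \eqref{eq:liouville} are odd in $s$. If $c\ne\tilde c$, then $c^{-2}-1\in\mathcal Z_m$ for large $m$, by the second alternative in (4). Hence $c=\tilde c$. Lemma~\ref{lem:source}, applied to $\Psi-\tilde\Psi$, gives $f=\tilde f$.

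In the setting of Theorem~\ref{thm:general}, take $b=c_0^{-2}-1$. The first alternative in (4) gives $Q=\tilde Q$ in the same way, and then $\Psi=\tilde\Psi$. The functions $\sqrt\sigma$ and $\sqrt{\tilde\sigma}$ both solve $\Delta w=Q^0w$, and they agree outside $\Omega$. By unique continuation they agree everywhere. Now \eqref{eq:liouville} gives $c=\tilde c$, $f=\tilde f$ and $h=\tilde h$.

For the heat equation the sources are even in $s$, and both arguments apply unchanged. For the Schr\"odinger equation take $\kappa=0$ and $V_0\in\mathscr V\setminus\bigcup_m\mathcal Z_m$. The first alternative in (4) gives $V=\tilde V$, and Lemma~\ref{lem:source} gives $f=\tilde f$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:split}}\label{app:split}

Choose coordinates in which $\omega$ has latitude $N^{-3}$ and longitude $0$. Write the normalized spherical harmonics as $Y_{\ell m}=p_{\ell m}(\vartheta)e^{\mathrm im\varphi}$, where $\vartheta$ is the latitude. Let $N\le\ell\le\frac{11}{10}N$ and $0\le m\le\ell$. The explicit formulas used below are classical \cite{Edm}.

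\emph{Values at $\omega$.} Put $a_k=4^{-k}\binom{2k}k$, so that $a_k\ge\frac12(k+1)^{-1/2}$. If $\ell-m$ is even, then
\[
p_{\ell m}(0)^2=\frac{2\ell+1}{4\pi}\,a_{(\ell+m)/2}\,a_{(\ell-m)/2}\ge c.
\]
If $\ell-m$ is odd, then $p_{\ell m}(0)=0$ and
\[
|p_{\ell m}'(0)|=\sqrt{(\ell-m)(\ell+m+1)}\,|p_{\ell,m+1}(0)|\ge c.
\]
Bernstein's inequality gives $|p_{\ell m}'|\le CN^{3/2}$ and $|p_{\ell m}''|\le CN^{5/2}$. In both cases it follows that
\begin{equation}\label{eq:pvalue}
|p_{\ell m}(N^{-3})|\ge cN^{-3}.
\end{equation}

\emph{A perturbation that separates $m$ from $-m$.} Let $\beta'$ be a standard Gaussian vector in the space of real spherical polynomials with degrees in $(\frac85N,3N]$. Put $t_{\ell m}=\int_S\beta'Y_{\ell m}^2$. Gaunt's formula gives
\[
\Bigl|\int_SY_{\ell m}^2\overline{Y_{2\ell,2m}}\Bigr|=\frac{(2\ell+1)\,C_0C_m}{\sqrt{4\pi(4\ell+1)}},\qquad
C_m^2=\binom{2\ell}{\ell+m}^2\binom{4\ell}{2\ell+2m}^{-1}.
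\]
The middle term of Vandermonde's sum is the largest, so $C_m^2\ge1/(2\ell+1)$. For $m\ge1$, the Gaussian variable $\Im t_{\ell m}$ therefore has standard deviation at least $cN^{-1/2}$. The probability that $|\Im t_{\ell m}|<N^{-4}$ for some $(\ell,m)$ with $m\ge1$ is thus $O(N^{-3/2})$. Also $\|\beta'\|_\infty\le CN\|\beta'\|_{L^2}\le CN^2$ with probability at least $\frac12$. We can therefore fix $\beta'$ with
\[
\|\beta'\|_\infty\le CN^2,\qquad|\Im t_{\ell m}|\ge N^{-4}\quad(m\ge1).
\]

\emph{The spectrum.} Put $\beta_{N,\omega}=x_3^2+N^{-21}\beta'$. Property (a) is clear. The operator $\Pi_\ell x_3^2\Pi_\ell$ acts on $Y_{\ell,\pm m}$ as multiplication by
\[
\frac{2\ell(\ell+1)-2m^2-1}{(2\ell-1)(2\ell+3)}.
\]
These numbers are at least $cN^{-2}$ apart. For $m\ge1$, the quadratic form of $\beta'$ on the unit vectors $\sqrt2\,p_{\ell m}\cos(m\varphi-\theta)$ equals a constant plus $\Re(e^{-2\mathrm i\theta}t_{\ell m})$. The compression of $\beta'$ to this eigenspace thus has two eigenvalues at distance $2|t_{\ell m}|\ge2N^{-4}$. Its eigenvectors correspond to $\theta=\frac12\arg t_{\ell m}$ and $\theta=\frac12\arg t_{\ell m}+\frac\pi2$. For both,
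\[
|\cos\theta|\ge\tfrac12|\sin\arg t_{\ell m}|\ge cN^{-6}.
\]
By \eqref{eq:pvalue}, these eigenvectors have modulus at least $cN^{-9}$ at $\omega$, and so does $Y_{\ell0}$.

The coupling between different eigenspaces changes each compressed block by
\[
O\bigl((N^{-21}N^2)^2N^2\bigr)=O(N^{-36}).
\]
The exact eigenvalues are therefore at least $N^{-25}$ apart. The exact eigenfunctions differ from those above by $O(N^{-11})$ in $L^2$, and hence by $O(N^{-21/2})$ at $\omega$. This proves (b).\qed

\section{Nonuniqueness for the constant background}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
We use the classical invariance under changes of variables. For radial waves it does not require anisotropic coefficients. Let $\rho$ be a smooth increasing diffeomorphism of $[0,\infty)$, different from the identity. Assume that $\rho(r)=r$ for small $r$ and for $r\ge r_1$, where $\overline{B_{r_1}}\subset\Omega$. Let $f\ne0$ be smooth and radial, with support in a ball about the origin on which $\rho(r)=r$. Let $u(r,t)$ solve \eqref{eq:wave} with $c=\sigma=1$ and $h=0$.

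The function $\tilde u(r,t)=u(\rho(r),t)$ satisfies
\[
\rho^2\rho'\,\partial_t^2\tilde u=\partial_r\Bigl(\frac{\rho^2}{\rho'}\,\partial_r\tilde u\Bigr).
\]
It therefore solves \eqref{eq:wave} with the same initial data and with the smooth coefficients
\[
\tilde c^{-2}=\frac{\rho^2\rho'}{r^2},\qquad\tilde\sigma=\frac{\rho^2}{r^2\rho'}.
\]
The two solutions agree for $r\ge r_1$. Finally, $\tilde c\equiv1$ would force $\rho^3=r^3$, so the media are different.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bel} M.~I. Belishev, \emph{An approach to multidimensional inverse problems for the wave equation}, Dokl. Akad. Nauk SSSR \textbf{297} (1987), 524--527.

\bibitem{CJLLT} L.~Chen, Y.~Jiang, H.~Liu, C.~W.~K. Lo and L.~Tao, \emph{Determining evolutionary equations from a single passive boundary observation}, arXiv:2505.08473.

\bibitem{CH} T.~Christiansen and P.~D. Hislop, \emph{The resonance counting function for Schr\"odinger operators with generic potentials}, Math. Res. Lett. \textbf{12} (2005), 821--826.

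\bibitem{Edm} A.~R. Edmonds, \emph{Angular Momentum in Quantum Mechanics}, Princeton University Press, 1957.

\bibitem{Fei} A.~Feizmohammadi, \emph{Reconstruction of 1-D evolution equations and their initial data from one passive measurement}, arXiv:2501.10590.

\bibitem{FK} A.~Feizmohammadi and K.~Krupchyk, \emph{Inverse spectral problems with sparse data and applications to passive imaging on manifolds}, arXiv:2507.22723.

\bibitem{FH} D.~Finch and K.~S. Hickmann, \emph{Transmission eigenvalues and thermoacoustic tomography}, Inverse Problems \textbf{29} (2013), 104016.

\bibitem{JLNZ} Y.~Jiang, H.~Liu, T.~Ni and K.~Zhang, \emph{Fourier--Laplace injectivity for oblique and polygonal cylinders in passive inverse problems}, arXiv:2610.12983.

\bibitem{KKL} A.~Katchalov, Y.~Kurylev and M.~Lassas, \emph{Inverse Boundary Spectral Problems}, Chapman \& Hall/CRC, 2001.

\bibitem{KL} Y.~Kian and H.~Liu, \emph{Uniqueness and stability in determining the wave equation from a single passive boundary measurement}, Comm. Partial Differential Equations \textbf{51} (2026); arXiv:2507.10012.

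\bibitem{KU} Y.~Kian and G.~Uhlmann, \emph{Determination of the sound speed and an initial source in photoacoustic tomography}, Trans. Amer. Math. Soc. \textbf{378} (2025).

\bibitem{KM} C.~Knox and A.~Moradifam, \emph{Determining both the source of a wave and its speed in a medium from boundary measurements}, Inverse Problems \textbf{36} (2020); arXiv:1803.06750.

\bibitem{LU} H.~Liu and G.~Uhlmann, \emph{Determining both sound speed and internal source in thermo- and photo-acoustic tomography}, Inverse Problems \textbf{31} (2015), 105005.

\bibitem{MZ} S.~Ma and Q.~Zhai, \emph{Lipschitz stability in the simultaneous recovery of wave speed and initial source}, arXiv:2609.30767.

\bibitem{Mor1} A.~Moradifam, \emph{Simultaneous recovery of the initial source and sound speed for the wave equation under a constitutive constraint}, arXiv:2607.19799.

\bibitem{Mor2} A.~Moradifam, \emph{Localization of sparse passive sources with unknown wave speed from low-frequency boundary data}, arXiv:2611.39884.

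\bibitem{Olv} F.~W.~J. Olver, \emph{Asymptotics and Special Functions}, Academic Press, 1974.

\bibitem{PBK} L.~Pestov, V.~Bolgova and O.~Kazarina, \emph{Numerical recovering of a density by the BC-method}, Inverse Probl. Imaging \textbf{4} (2010), 703--712.

\bibitem{St} P.~Stefanov, \emph{Sharp upper bounds on the number of the scattering poles}, J. Funct. Anal. \textbf{231} (2006), 111--142.

\bibitem{SU09} P.~Stefanov and G.~Uhlmann, \emph{Thermoacoustic tomography with variable sound speed}, Inverse Problems \textbf{25} (2009), 075011.

\bibitem{SU13a} P.~Stefanov and G.~Uhlmann, \emph{Recovery of a source term or a speed with one measurement and applications}, Trans. Amer. Math. Soc. \textbf{365} (2013), 5737--5758.

\bibitem{SU13b} P.~Stefanov and G.~Uhlmann, \emph{Instability of the linearized problem in multiwave tomography of recovery both the source and the speed}, Inverse Probl. Imaging \textbf{7} (2013), 1367--1377.

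\bibitem{SyU} J.~Sylvester and G.~Uhlmann, \emph{A global uniqueness theorem for an inverse boundary value problem}, Ann. of Math. \textbf{125} (1987), 153--169.

\bibitem{Tat} D.~Tataru, \emph{Unique continuation for solutions to PDE's; between H\"ormander's theorem and Holmgren's theorem}, Comm. Partial Differential Equations \textbf{20} (1995), 855--884.

\bibitem{Zw} M.~Zworski, \emph{Sharp polynomial bounds on the number of scattering poles of radial potentials}, J. Funct. Anal. \textbf{82} (1989), 370--403.

\end{thebibliography}

\end{document}
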